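\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sE}{\mathsf{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}

\title{Bethe's level density formula for a self-bound system\\ of interacting fermions}
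\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Bethe's formula for the number of bound states of $N$ fermions in $\R^3$ that attract each other through a finite range pair potential, in the mean-field scaling and with no external potential. For every sufficiently large coupling constant, and for $N$ outside a set of density zero, the number of eigenvalues within $E$ of the ground state energy is $\exp((2+o(1))\sqrt{aNE})$. The constant $a$ is given by Thomas--Fermi theory, and $E$ may be any number below the particle separation energy.
\end{abstract}

\section{Introduction and main result}

We study $N$ fermions with $q\ge1$ internal states, described by the operator
\[
 H_N=-\hbar^2\sum_{i=1}^N\Delta_{x_i}-\frac{\kappa}{N}\sum_{i<j}W(x_i-x_j),\qquad \hbar=(q/N)^{1/3},
\]
on $\bigwedge^NL^2(\R^3;\mathbb{C}^q)$, where $\kappa>0$. Let $H_N^{\rm int}$ be this operator with the centre of mass removed. We write $E_N$ for the bottom of its spectrum and $\Sigma_N$ for the bottom of its essential spectrum. Our object is the number of levels with excitation energy at most $E$,
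\[
 \cN_N(E)=\Tr\one_{(-\infty,E_N+E]}(H_N^{\rm int}).
\]
The interaction belongs to the following class.

\begin{assumption}\label{as:W}
$W=w*w$, where $w\in C_0^\infty(\R^3)$ is real, radial and supported in the unit ball, and $\Delta W(0)=-6$.
\end{assumption}

The factorisation allows us to write the interaction as minus a square. Smoothness keeps the number of relevant mean fields small. The radius of the support and the value of $\Delta W(0)$ are only normalisations.

For large $\kappa$ the Thomas--Fermi functional
\[
 \tfrac35(6\pi^2)^{2/3}\int\rho^{5/3}-\frac\kappa2\iint W(x-y)\rho(x)\rho(y)\,dx\,dy,\qquad \rho\ge0,\quad\int\rho=1,
\]
has a unique minimiser up to translations (Lemma~\ref{lem:TF}). It satisfies $\rho=(6\pi^2)^{-1}(\mu+\kappa W*\rho)_+^{3/2}$ with some $\mu<0$. We put
\begin{equation}\label{eq:a}
 a=\frac1{24}\int_{\R^3}(\mu+\kappa W*\rho)_+^{1/2}\,dx .
\end{equation}
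Thus $aN$ is $\pi^2/6$ times the semiclassical density of one-particle levels at the Fermi energy.

\begin{thm}\label{thm:main}
Let $W$ satisfy Assumption~\ref{as:W}. There is $\kappa_0$ such that for every $\kappa\ge\kappa_0$ there is a set $\mathcal S\subset\mathbb N$ of natural density one with
\begin{equation}\label{eq:main}
 \lim_{\mathcal S\ni N\to\infty}\frac{\log\cN_N(E)}{\sqrt N}=2\sqrt{aE}\qquad\text{for all }0<E<|\mu|.
\end{equation}
\end{thm}

The range of energies cannot be enlarged, because $|\mu|$ is the separation energy.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, let $N\to\infty$ in $\mathcal S$. Then $\Sigma_N-E_N\to|\mu|$. Suppose that $k_N$ are positive integers with $N^{-1/2}\log k_N\to s<2\sqrt{a|\mu|}$. Then $H_N^{\rm int}$ has at least $k_N$ eigenvalues below $\Sigma_N$ for large $N$, and the $k_N$-th one is $E_N+s^2/(4a)+o(1)$.
\end{corollary}

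The theorem is not a standard semiclassical statement. An excitation energy of order one corresponds to the temperature $N^{-1/2}$, which is much smaller than $\hbar$. We therefore need Weyl's law in windows of width $\hbar^{3/2}$, and we obtain it by counting lattice points in annuli of radius $R$ and width $R^{-1/2}$. Asymptotics for such annuli are not known for all $R$ even for a circle. This is the origin of the exceptional set of $N$, which we are not able to remove. We also do not treat intermediate couplings or Coulomb forces.

The proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are completed in Section~\ref{sec:proof}. The argument has three parts. First we prove Weyl's law at the scale $\hbar^{3/2}$ for radial potentials, for most $N$, and use it to find a self-consistent spherical mean field.

The second part removes the spherical symmetry. A deformed mean field has no usable quantisation rule, and it could lower the energy or raise the level density. We exclude both effects with a bound on the response of the Fermi sea that holds far below the scale $\hbar$ (Lemma~\ref{lem:second}).

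In the third part we localise the many-body wave function in the space of mean fields. This compares $H_N^{\rm int}$ with $e^{o(\sqrt N)}$ systems of independent particles, with an error $o(1)$ in the energy.

Formula \eqref{eq:main} was proposed by Bethe \cite{Bethe} for the levels of a heavy nucleus; see also \cite{vLU}. His derivation treats the nucleons as independent particles whose levels have a smooth density. Corrections due to shell structure are discussed, again for independent particles, in \cite{LMR}. To our knowledge the formula has not been proved before for an interacting self-bound system. Thomas--Fermi theory is known to give the energy and the free energy of mean-field fermions up to $o(N)$ \cite{HT,LY,FLS,LMT}, and this accuracy does not see an entropy of order $\sqrt N$. Much finer results are available for repulsive forces on the torus \cite{BNPSS,CHN}. They concern the ground state and excitations with energy of order $\hbar$.

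Several of our tools come from earlier work. Mean square estimates for lattice points in convex domains and thin annuli were developed in \cite{Bleher,BL}, and we use Jarn\'ik's argument \cite{Jarnik}. Replacing an attractive interaction by a family of mean fields is the idea of the approximating Hamiltonian method \cite{Bog}. Lemma~\ref{lem:second} is a relative of the inequality of \cite{FLLS} for the homogeneous gas. Its proof decomposes the spectrum dyadically around the Fermi level and estimates the blocks by commutators and eigenvalue counts, as Fournais and Mikkelsen \cite{FM} do down to the scale $\hbar$. Below that scale we count classical resonances.

\section{Preliminaries}

\subsection{Assumptions and notation}

Put $\eps=\kappa^{-1/4}$, which is small throughout, and
\[
 R=\hbar^{-1},\qquad T=N^{-1/2},\qquad B_r=\{|x|<r\}.
\]
The notation $X\lesssim Y$ or $X=O(Y)$ means $|X|\le CY$, where $C$ depends only on $w$, $q$ and the number of derivatives involved. In $\lesssim_\eps$, $O_\eps$, $o(\cdot)$ and the phrase ``for large $N$'' we allow dependence on $\eps$ and on all other quantities that are fixed as $N\to\infty$.

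After the substitution $x\to\eps x$ the operator $\eps^2H_N$ becomes, up to an additive constant,
\[
 H=-\hbar^2\sum_i\Delta_{x_i}+\frac1N\sum_{i<j}D(x_i-x_j),\qquad D(x)=\eps^{-2}\big(W(0)-W(\eps x)\big).
\]
The product $aE$ does not change. From now on we work with $H$, and $E_N$, $\Sigma_N$, $\cN_N$, $a$ refer to the new units. With $d(x)=\min(|x|^2,\eps^{-2})$ and $\beta=\norm{\Delta w}^2/120>0$ we have
\begin{equation}\label{eq:D}
 D\asymp d,\qquad \nabla^2D=2+O(\eps^2d),\qquad D=|x|^2-\beta\eps^2|x|^4+O(\eps^4),
\end{equation}
the last relation holding with all derivatives on bounded sets.

The function $\Psi^\infty(x)=\eps^{-1}(w(\cdot-\eps x)-w)\in L^2(\R^3)$ satisfies
\begin{equation}\label{eq:square}
 D(x-y)=D(x)+D(y)-\scp{\Psi^\infty(x)}{\Psi^\infty(y)}.
\end{equation}
We need a version of it with precompact range. Let $\vartheta\ge0$ be smooth and radial, with $\vartheta=0$ on $B_1$ and $\vartheta=\norm w$ outside $B_2$. In the real Hilbert space $\fh=L^2(B_3)\oplus\R$ define
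\[
 \Psi(x)=\big(\one_{B_3}\Psi^\infty(x),\,\eps^{-1}\vartheta(\eps x)\big),\qquad Z(\varrho)=\int\Psi\,d\varrho,\qquad V_\zeta=D-\scp\zeta\Psi ,
\]
for probability measures $\varrho$ and $\zeta\in\fh$. Note that $V_\zeta(0)=0$ and that $V_\zeta$ is constant near infinity. Put $Y(\varrho)=\iint D(x-y)\,d\varrho\,d\varrho$. Since $\norm{\int\Psi^\infty d\varrho}\le\norm{Z(\varrho)}$, the identity \eqref{eq:square} gives
\begin{align}
 \tfrac12Y(\varrho)&\ge\int V_\zeta\,d\varrho+\tfrac12\norm\zeta^2-\tfrac12\norm{Z(\varrho)-\zeta}^2,&&\zeta\in\fh,\label{eq:low}\\
 \tfrac12Y(\varrho)&\le\int V_\zeta\,d\varrho+\tfrac12\norm\zeta^2,&&\zeta\in L^2(B_3)\oplus0.\label{eq:up}
\end{align}

Let $\fh_0\subset\fh$ be the orthogonal complement of the three vectors $(\partial_jw,0)$. For $\zeta\in\fh_0$ the function $\scp\zeta\Psi$ vanishes to second order at the origin. Hence
\begin{equation}\label{eq:weak}
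 |\scp\zeta{\Psi(x)}|\lesssim\eps\norm\zeta\,d(x),\qquad \norm{\scp\zeta\Psi}_{C^p(B_5)}\lesssim\eps\norm\zeta .
\end{equation}

\subsection{Thomas--Fermi theory}

In the new units the functional is $\cE(\rho)=\frac35(6\pi^2)^{2/3}\int\rho^{5/3}+\frac12Y(\rho)$. Fix $C_0$, independent of $\eps$, such that $\inf\cE\le C_0/4-1$.

\begin{lemma}\label{lem:centre}
If $Y(\varrho)<C_0$, then $D*\varrho$ has a unique minimum point $c(\varrho)$, and its Hessian there is at least $1$. If $c(\varrho)=0$, then $Z(\varrho)\in\fh_0$ and $\norm{Z(\varrho)}\lesssim\eps$.
\end{lemma}

\begin{proof}
The minimum of $D*\varrho$ is at most $Y(\varrho)$. So it is attained, and $\int d(x-c)\,d\varrho\lesssim1$ at every minimum point $c$. Two such points are therefore at distance $O(1)$. By \eqref{eq:D} the Hessian is $2+O(\eps^2)$ on the segment between them, which proves the first claim. The equation $\nabla D*\varrho(0)=0$ says that $Z(\varrho)\in\fh_0$, and the norm bound follows from \eqref{eq:weak}.
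\end{proof}

Let $\cK=\{\zeta\in\fh_0:\norm\zeta\le C_1\eps\}$, where $C_1$ is large enough for Lemmas~\ref{lem:centre} and~\ref{lem:TF} and independent of $\eps$. For $\zeta\in\cK$,
\begin{equation}\label{eq:V}
 V_\zeta=|x|^2+O(\eps^2)\ \text{ in every }C^p(B_5),\qquad V_\zeta\ge7\ \text{ outside }B_3 .
\end{equation}

\begin{lemma}\label{lem:TF}
The functional $\cE$ has a unique minimiser up to translations. It can be taken radial, and then
\[
 \rho_*=(6\pi^2)^{-1}(\mu_*-V_*)_+^{3/2},\qquad V_*=V_{\zeta_*}=D*\rho_*-(D*\rho_*)(0),\qquad\zeta_*=Z(\rho_*).
\]
Moreover $\norm{\zeta_*}\le C_1\eps/2$, $3<\mu_*<4$, and $\rho_*$ is supported in $B_2$.
\end{lemma}

\begin{proof}
For $\zeta\in\cK$ let $J(\zeta)$ be the minimum over probability densities of
\[
 \tfrac35(6\pi^2)^{2/3}\int\rho^{5/3}+\int V_\zeta\rho+\tfrac12\norm\zeta^2 .
\]
It is attained only at $\rho_\zeta=(6\pi^2)^{-1}(\mu_\zeta-V_\zeta)_+^{3/2}$. Here $\mu_\zeta=48^{1/3}+O(\eps^2)$, so $\rho_\zeta$ is supported in $B_2$. The gradient of $J$ is $\zeta-P_0Z(\rho_\zeta)$, where $P_0$ is the projection onto $\fh_0$. By \eqref{eq:weak}, the map $\zeta\mapsto P_0Z(\rho_\zeta)$ sends $\cK$ into $\cK/2$ and has Lipschitz constant $O(\eps^2)$. Thus $J$ is strictly convex and has a unique critical point $\zeta_*$.

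By symmetry $\zeta_*$ and $\rho_*=\rho_{\zeta_*}$ are radial. So $\zeta_*=Z(\rho_*)\in L^2(B_3)\oplus0$, and $\cE(\rho_*)\le J(\zeta_*)$ by \eqref{eq:up}. If $\cE(\rho)<C_0/2$, translate $\rho$ so that $c(\rho)=0$. Then \eqref{eq:low} gives $\cE(\rho)\ge J(Z(\rho))\ge J(\zeta_*)$, with equality only for $\rho=\rho_*$. The formula for $V_*$ follows from \eqref{eq:square}.
\end{proof}

In the new units
\[
 a=\frac{\pi^2}6\nu,\qquad\nu=\frac1{4\pi^2}\int(\mu_*-V_*)_+^{1/2},
\]
and $|\mu|$ is replaced by
\begin{equation}\label{eq:S}
 S=V_*(\infty)-\mu_*=D(\infty)-\int D\rho_*-\mu_*>0 .
\end{equation}

Let $h_\zeta$ be $-\hbar^2\Delta+V_\zeta$ on $L^2(B_5;\mathbb C^q)$ with Dirichlet conditions, and let $h_*=h_{\zeta_*}$. We use the following consequences of \eqref{eq:V} and Agmon's estimates \cite[Chapter~6]{DS}, which are uniform in $\zeta\in\cK$. The eigenvalues below $6$ of $h_\zeta$ and of $-\hbar^2\Delta+V_\zeta$ on $\R^3$ agree up to errors exponentially small in $R$. The corresponding eigenfunctions, even after multiplication by $|x|$, are exponentially small in $L^2$ outside $B_4$.

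\subsection{Weyl asymptotics in short windows}

Let $V$ be radial, with $V(0)=0$ and $V=|x|^2+O(\eps^2)$ in every $C^p(B_5)$. Denote by $e_{n\ell}$, $n\ge0$, the Dirichlet eigenvalues of $-\hbar^2\Delta+V$ on $B_5$ with angular momentum $\ell$. Each has multiplicity $q(2\ell+1)$. Put
\[
 I_n=\hbar(n+\tfrac12),\qquad L_\ell=\hbar(\ell+\tfrac12).
\]
Let $e=\sE(I,L)$ be the solution of $I=\pi^{-1}\int(e-V(r)-L^2/r^2)_+^{1/2}dr$. For radial $g$, let $\av g(I,L)$ be the time average of $g$ along the classical orbit with this energy and with angular momentum $L$. We write $\av g_0$ for the average when $V=|x|^2$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:BS}
On $\Gamma=\{I,L\ge0:4I+2L\le11/2\}$ the functions $\sE$ and $\av g$ are smooth, with bounds uniform in $V$, and
\begin{equation}\label{eq:Eexp}
 \sE=4I+2L+\av{V-|x|^2}_0+O(\eps^4)
\end{equation}
with all derivatives. There is an integer $p_0$ such that, for $(I_n,L_\ell)\in\Gamma$ and a normalised eigenfunction $\varphi$ belonging to $(n,\ell)$,
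\[
 e_{n\ell}=\sE(I_n,L_\ell)+O(\hbar^2),\qquad \scp\varphi{g\varphi}=\av g(I_n,L_\ell)+O(\hbar^2\norm g_{C^{p_0}}).
\]
\end{lemma}

All levels with $e_{n\ell}\le5$ belong to $\Gamma$. Now take $V=V_*$. The curve $\sE=\mu_*$ is a graph $I=\iota(L)$, $0\le L\le L_*$, with $\iota(L_*)=0$. Along it we put $\Omega(L)=\partial_I\sE=4+O(\eps^2)$.

By \eqref{eq:D} we have $V_*=(1+c_\eps)|x|^2-\beta\eps^2|x|^4+O(\eps^4)$ with $c_\eps=O(\eps^2)$. With $e=4I+2L$ one computes $\av{|x|^2}_0=e/2$ and $\av{|x|^4}_0=3e^2/8-L^2/2$. Therefore \eqref{eq:Eexp} gives
\begin{equation}\label{eq:twist}
 \iota'=-\tfrac12+O(\eps^2),\qquad\iota''=-\tfrac14\beta\eps^2+O(\eps^4).
\end{equation}
In action variables the phase space integrals read
\begin{equation}\label{eq:phase}
 \int\rho_*g=\int_0^{L_*}\!\!\int_0^{\iota(L)}2L\av g\,dI\,dL,\qquad \nu=\int_0^{L_*}\frac{2L}{\Omega(L)}\,dL .
\end{equation}

Let $\psi(t)=t-\lfloor t\rfloor-\frac12$, and for $0\le x\le L_*$ set
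\[
 \theta_\ell=R\,\iota(L_\ell)-\tfrac12,\qquad P_N(x,y)=\sum_{\ell:\,L_\ell\le x}\psi(\theta_\ell+y).
\]
For $y<y'$ we have
\begin{equation}\label{eq:count}
 \#\{(n,\ell)\in\Z\times\mathbb N_0:L_\ell\le x,\ y<n-\theta_\ell\le y'\}=(y'-y)(xR+O(1))-P_N(x,y')+P_N(x,y).
\end{equation}

\begin{lemma}\label{lem:ms}
Let $|||\cdot|||$ be the root mean square over $N_0\le N<2N_0$, and let $R_0=(N_0/q)^{1/3}$. Uniformly for $0\le x\le L_*$ and $R_0^{-3/5}\le|y|\le1$,
\[
 |||P_N(x,0)|||\lesssim_\eps R_0^{1/2},\qquad|||P_N(x,y)-P_N(x,0)|||\lesssim_\eps R_0^{1/2}|y|^{1/6}.
\]
\end{lemma}

\begin{proof}
Put $\mathrm e(t)=e^{2\pi it}$, $M_0=\lceil R_0^{3/5}\rceil$ and $S_k=\sum_{L_\ell\le x}\mathrm e(k\theta_\ell)$. By Vaaler's theorem \cite{Vaaler},
\[
 \Big|\psi(t)-\sum_{0<|k|\le M_0}a_k\mathrm e(kt)\Big|\le\sum_{|k|\le M_0}b_k\mathrm e(kt),\qquad|a_k|\le|k|^{-1},\quad|b_k|\le M_0^{-1}.
\]
The term $b_0$ contributes $O(R_0^{2/5})$, which is admissible. It is therefore enough to show that
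\begin{equation}\label{eq:Sk}
 \Big|\Big|\Big|\sum_{1\le k\le M_0}c_kS_k\Big|\Big|\Big|\lesssim_\eps R_0^{1/2}\eta^{1/6}
 \qquad\text{if }|c_k|\le\min(\eta,1/k),\quad R_0^{-3/5}\le\eta\le1 .
\end{equation}

The phase $k\theta_\ell$ has second derivative in $\ell$ of exact order $k/R$, and derivatives of order $p$ bounded by $O(kR^{1-p})$. Van der Corput's transformation \cite[Theorem~8.16]{IK} then gives
\[
 S_k=\sqrt{R/k}\sum_{\iota'(x)<j/k<\iota'(0)}A_{kj}\,\mathrm e(R\,\omega(k,j))+O_\eps(\sqrt{R/k}+\log R).
\]
Here $A_{kj}=O_\eps(1)$ does not depend on $R$, and $\omega(k,j)=k\iota(L)-jL$ at the point where $\iota'(L)=j/k$. The error terms are admissible in \eqref{eq:Sk}.

Consider the pairs with $M\le k<2M$. The function $\omega$ is positive and homogeneous of degree one. By \eqref{eq:twist} its level curves in this region have length $O(M)$ and curvature of exact order $1/M$. The pairs for which $\omega$ lies in a given interval of length $1/R_0$ are within $O_\eps(1/R_0)$ of such a curve. No three of them are collinear, because $1/R_0=o(1/M)$. No three lie in a disc of radius $cM^{1/3}$, with $c$ small, because they would span a triangle of area less than $1/2$. So there are $O_\eps(M^{2/3})$ of them.

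Let $F(R)=\sum u_{kj}\mathrm e(R\omega(k,j))$ be a sum over this block. Integrate $|F|^2$ against a majorant of $\one_{[R_0,2R_0]}$ whose Fourier transform is supported in $[-1/R_0,1/R_0]$. This gives
\[
 R_0^{-1}\int_{R_0}^{2R_0}|F|^2\,dR\lesssim_\eps M^{2/3}\sum|u_{kj}|^2 ,
\]
and the same bound with an extra factor $M^2$ for $F'$. The points $R=(N/q)^{1/3}$ have spacing of order $R_0^{-2}\ll1/M$. By the one-dimensional Sobolev inequality the bound therefore also holds for $|||F|||^2$. The block has $O(M^2)$ terms, so it contributes $O_\eps(R_0^{1/2}\min(\eta,1/M)M^{5/6})$ to \eqref{eq:Sk}. Now sum over dyadic $M$.
\end{proof}

We call a sequence of integers $N\to\infty$ \emph{regular} if the following hold along it.
\begin{enumerate}[(R1)]
\item $|P_N(L_*,0)|+\int_0^{L_*}|P_N(x,0)|\,dx$ is bounded by a constant times $R^{1/2}$.
\item $P_N(x,\alpha R^{-1/2})-P_N(x,0)=o(R^{1/2})$ for every $x\in[0,L_*]$ and $\alpha\in\R$.
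\item $|P_N(L_*,y)-P_N(L_*,0)|\le R|y|$ for all $y=\pm2^{-j}$ with $R^{-1/2}\le|y|\le1$.
\end{enumerate}

\begin{corollary}\label{cor:regular}
For every $\eta>0$ there is a regular sequence of lower density at least $1-\eta$.
\end{corollary}

\begin{proof}
Apply Chebyshev's inequality in each dyadic block of $N$. With a large constant, (R1) fails for an arbitrarily small proportion of $N$. Condition (R3) fails for a proportion $O_\eps(R_0^{-1/6})$. For fixed $x$ and $\alpha$, the difference in (R2) with $y=\alpha R_0^{-1/2}$ is $o(R_0^{1/2})$ outside a proportion $o(1)$. A diagonal argument gives this for a countable dense set of $(x,\alpha)$. The left side of \eqref{eq:count} is monotone in $x$, $y$ and $y'$, so (R2) follows.
\end{proof}

\emph{From now on $N$ runs through a regular sequence.} We call $h=h_*-\mu_*+G_0$ \emph{admissible} if $G_0$ is real and radial, possibly depending on $N$, and $\norm{G_0}_{C^p}=O_\eps(T)$ for every $p$. For a function $G$ on $B_5$ with spherical average $G^\circ$, put
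\[
 \nu(G)=\int_0^{L_*}2L\,\Omega(L)^{-1}\av{G^\circ}(\iota(L),L)\,dL,\qquad\text{so that }\nu(1)=\nu .
\]

\begin{prop}\label{prop:weyl}
Let $h$ be admissible.
\begin{enumerate}[(i)]
\item For each $\eta>0$ and all large $N$, we have $\Tr\one_{[-\sigma,\sigma]}(h)\lesssim N\sigma(1+\sigma)^{1/2}$ for all $\sigma\ge\eta T$.
\item If $f$ is bounded, piecewise continuous and exponentially decaying, then
\[
 \Tr[f(h/T)G]=\sqrt N\Big(\nu(G)\int f+o(1)\norm G_{C^{p_0+1}}\Big).
\]
\item $\Tr[\one_{(-\infty,\mu_*]}(h_*)G]=N\int\rho_*G+O_\eps(\sqrt N)\norm G_{C^{p_0+1}}$.
\end{enumerate}
\end{prop}

\begin{proof}
By rotation invariance we may replace $G$ by $G^\circ$. By Lemma~\ref{lem:BS} and the Feynman--Hellmann formula, the eigenvalues of $h$ that are of size $O_\eps(T)$ are
\[
 \hbar\,\Omega(L_\ell)(n-\theta_\ell)+\av{G_0}(\iota(L_\ell),L_\ell)+o(T).
\]
Consider the measure that gives the mass $N^{-1/2}q(2\ell+1)$ to the point $(L_\ell,\alpha)$, where $T\alpha$ is the eigenvalue of $h$ with labels $(n,\ell)$. If $G_0=0$, then \eqref{eq:count} and (R2) show that it converges vaguely to $2L\Omega^{-1}\,dL\,d\alpha$. In general, $\av{G_0}/T$ converges uniformly along subsequences to a continuous function of $L$. A shift of $\alpha$ by such a function does not change the limit.

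This proves (i) for $\eta T\le\sigma\le AT$, with any fixed $A$. For $AT\le\sigma\le1$ and $A$ large, the levels counted in (i) satisfy $|n-\theta_\ell|\le R\sigma$. Then (R3), or the trivial bound if $R\sigma\ge1/4$, gives the claim. For $\sigma\ge1$ we compare with the Dirichlet Laplacian. Statement (ii) follows from the vague convergence, Lemma~\ref{lem:BS} and (i). It is uniform in $G$ by compactness.

For (iii), take $\norm G_{C^{p_0+1}}=1$. By Lemma~\ref{lem:BS} and (i), the trace is
\[
 2qR\sum_{L_\ell\le L_*}L_\ell\sum_{0\le n\le\theta_\ell}\av{G^\circ}(I_n,L_\ell)+O_\eps(\sqrt N).
\]
The inner sum equals $R\int_0^{\iota(L_\ell)}\av{G^\circ}\,dI-\psi(\theta_\ell)\av{G^\circ}(\iota(L_\ell),L_\ell)+O(1/R)$. By the midpoint rule and \eqref{eq:phase}, the first term contributes $N\int\rho_*G+O(R)$. By partial summation and (R1), the second contributes $O_\eps(R^{3/2})=O_\eps(\sqrt N)$.
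\end{proof}

\section{Mean-field case}

For $t>0$ let $f_t(e)=t\log(1+e^{-e/t})$ and $\gamma_t(e)=-f_t'(e)=(1+e^{e/t})^{-1}$. Put $f_0(e)=\max(-e,0)$ and $\gamma_0=\one_{(-\infty,0]}$. The function $f_t$ increases with $t$. In this section we estimate
\[
 \cF_t(\zeta,m)=\tfrac N2\norm\zeta^2+mN-\Tr f_t(h_\zeta-m),\qquad\zeta\in\cK,
\]
with an error $o(1)$, for $t$ of order $T$.

\subsection{Auxiliary bounds}

The first lemma limits the number of resonances near the Fermi level.

\begin{lemma}\label{lem:res}
Let $b\ge1$ be an integer and $1/R\le\lambda\le1/4$. The number of $\ell\ge0$ with $L_{\ell+b}\le L_*$ for which both $\theta_\ell$ and $\theta_{\ell+b}$ are within $\lambda$ of an integer is
\[
 O\big(b^2\eps^{-2}(\lambda^2R+\sqrt{\lambda R})\big).
\]
\end{lemma}

\begin{proof}
Fix a residue class and put $x_j=\theta_{\ell_0+bj}$. By \eqref{eq:twist} the differences $x_{j+1}-x_j$ decrease in steps of exact order $\delta=b^2\eps^2/R$, and they stay in an interval of length $O(b)$. For the indices we count, $x_{j+1}-x_j$ is within $2\lambda$ of an integer $k$. There are $O(b)$ values of $k$. For each of them $j$ lies in an interval of length $O(\lambda/\delta+1)$.

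On that interval $x_j-kj$ is concave and varies by $O(\lambda^2/\delta+1)$. It lies within $\lambda$ of a given integer at most $O(\sqrt{\lambda/\delta}+1)$ times. If that integer is at distance $m\ge1$ below the maximum, the slope there is $\gtrsim\sqrt{\delta m}$, and the bound improves to $O(\lambda/\sqrt{\delta m}+1)$. Altogether we get $O(\lambda^2/\delta+\sqrt{\lambda/\delta}+1)$ indices. Now sum over the $O(b^2)$ choices of $\ell_0$ and $k$.
\end{proof}

In the next lemma $G$ need not be radial, and the implied constant does not depend on $\eps$.

\begin{lemma}\label{lem:second}
Let $h$ be admissible and $\eta>0$. For large $N$, all $t\in[\eta T,1/2]$ and all real $G$ with $\tau=\norm G_{C^1(B_5)}\le1/2$,
\begin{equation}\label{eq:second}
 \Tr f_t(h+G)-\Tr f_t(h)+\Tr[\gamma_t(h)G]\le C\log(1/\eps)\,N\tau^2 .
\end{equation}
\end{lemma}

\begin{proof}
If $\tau>t$, then $f_t\le f_\tau$, and Proposition~\ref{prop:weyl}(i) gives
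\[
 \Tr(f_\tau-f_t)(h)\lesssim N\tau^2,\qquad\Tr|\gamma_\tau-\gamma_t|(h)\lesssim N\tau .
\]
So we may replace $t$ by $\tau$, and it is enough to treat $\tau\le t$. We expand $s\mapsto\Tr f_t(h+sG)$ by Taylor's formula. Let $e_i$ be the eigenvalues of $h$ and $G_{ij}$ the matrix elements of $G$ in an eigenbasis.

We have $f_t'(e)=-\frac12+t\sum_{k\in\Z}(e-iy_k)^{-1}$, summed symmetrically, with $y_k=(2k+1)\pi t$. The third derivative is therefore $2t\sum_k\Tr[((h+sG-iy_k)^{-1}G)^3]$. By H\"older's inequality and Proposition~\ref{prop:weyl}(i), for $0\le s\le1$ its modulus is
\[
 \lesssim\tau^3\sum_i(|e_i|+t)^{-2}\lesssim N\tau^3/t\le N\tau^2 .
\]

The second derivative at $s=0$ is $\sum_{i,j}|G_{ij}|^2\chi(e_i,e_j)$, where $\chi\ge0$ is the divided difference of $f_t'$. If $\max(|e|,|e'|)>1/2$, then $\chi(e,e')\lesssim\exp(-\min(e,e')_+)$, so these pairs contribute $O(N\tau^2)$. For the other pairs let $\sigma\le1$ be the least number of the form $2^kt$, $k\ge0$, with $|e|,|e'|\le\sigma$. Then
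\[
 \chi(e,e')\lesssim t\sigma^{-2}+\sigma^{-1}\one_{\{|e-e'|\ge\sigma/4\}} .
\]
The first term contributes $\lesssim\sum_\sigma t\sigma^{-2}N\sigma\tau^2\lesssim N\tau^2$. It remains to bound $\sum_\sigma X_\sigma/\sigma$, where
\[
 X_\sigma=\sum_{|e_i|,|e_j|\le\sigma,\ |e_i-e_j|\ge\sigma/4}|G_{ij}|^2 .
\]

On the spectral subspace $|h|\le1$, the quadratic form of $[h,G]$ is $O(\hbar\tau)$. Hence $X_\sigma\lesssim N\sigma(\hbar\tau/\sigma)^2$, and the scales $\sigma\ge\hbar/8$ contribute $O(N\tau^2)$.

Now let $\sigma=\hbar\varsigma$ with $\varsigma<1/8$. A level in $[-\sigma,\sigma]$ has $|n-\theta_\ell|\le\lambda$, where $\lambda=\varsigma+O_\eps(R^{-1/2})\le1/4$. So there is at most one such level for each $\ell$, it has $L_\ell\le L_*$, and only pairs with $\ell'\ne\ell$ occur in $X_\sigma$. Let $\Pi_\ell$ be the projection onto angular momentum $\ell$. Commuting $G$ with the spherical Laplacian gives
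\[
 |\ell'(\ell'+1)-\ell(\ell+1)|\,\norm{\Pi_{\ell'}G\Pi_\ell}\lesssim(\ell+\ell'+1)\tau ,
\]
that is, $\norm{\Pi_{\ell'}G\Pi_\ell}\lesssim\tau/|\ell-\ell'|$.

Fix $b=|\ell-\ell'|$. The number of states that occur is $O(N\sigma)$ by Proposition~\ref{prop:weyl}(i). It is also at most $O(R)$ times the bound of Lemma~\ref{lem:res}. Since $N\sigma=qR^2\varsigma$ and $\varsigma\gtrsim\eta R^{-1/2}$, we obtain for large $N$
\[
 \frac{X_\sigma}\sigma\lesssim N\tau^2\sum_{b\ge1}b^{-2}\min\big(1,\ b^2\eps^{-2}(\varsigma+R^{-1/5})\big).
\]
There are $O(\log R)$ dyadic values of $\varsigma$. Their sum is
\[
 \lesssim N\tau^2\Big(\sum_bb^{-2}\log(b/\eps)+o(1)\Big),
\]
which proves \eqref{eq:second}.
\end{proof}

For $\xi\in\fh_0$ put $G_\xi=-\scp\xi\Psi$, so that $h_{\zeta+\xi}=h_\zeta+G_\xi$. By \eqref{eq:weak} we have $\norm{G_\xi}_{C^1}\lesssim\eps\norm\xi$. We now fix $\eps$ so small that the right side of \eqref{eq:second}, for $G=G_\xi$, is at most $N\norm\xi^2/6$. This determines $\kappa_0$. If $h_\zeta-m$ is admissible, $t=sT$ with $s>0$ fixed, and $\zeta,\zeta+\xi\in\cK$, it follows that for large $N$
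\begin{equation}\label{eq:convex}
 \cF_t(\zeta+\xi,m)\ge\cF_t(\zeta,m)+N\scp\zeta\xi+\Tr[\gamma_t(h_\zeta-m)G_\xi]+\tfrac N3\norm\xi^2 .
\end{equation}

\subsection{Mean-field case with spherical symmetry}

The Thomas--Fermi field is not accurate enough for our purpose, since its self-consistent correction changes the energy by a term of order one. We therefore construct the corrected field.

\begin{prop}\label{prop:radial}
For large $N$ there are a radial $\zeta_N\in\cK\cap(L^2(B_3)\oplus0)$ and $m_N\in\R$ such that
\[
 \norm{\zeta_N-\zeta_*}+|m_N-\mu_*|=O_\eps(T),
\]
and such that the admissible operator $\mathsf h=h_{\zeta_N}-m_N$ satisfies
\begin{equation}\label{eq:sc}
 \Tr\gamma_T(\mathsf h)=N,\qquad\Tr[\gamma_T(\mathsf h)G_\xi]=-N\scp{\zeta_N}\xi\quad(\xi\in\fh_0).
\end{equation}
\end{prop}

\begin{proof}
The function $m\mapsto\cF_T(\zeta,m)$ is strictly concave. Its maximum $\mathcal G(\zeta)$ is attained at the point $m(\zeta)$ where $\Tr\gamma_T(h_\zeta-m)=N$.

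Let $\zeta$ be radial with $\norm{\zeta-\zeta_*}=O_\eps(T)$. Proposition~\ref{prop:weyl}(i) and (iii) give $\Tr\gamma_T(h_\zeta-\mu_*)=N+O_\eps(\sqrt N)$. By (ii), increasing $\mu_*$ by $\alpha T$ increases this trace by $(\nu\alpha+o(1))\sqrt N$. Hence $m(\zeta)=\mu_*+O_\eps(T)$. By concavity it follows that $\mathcal G(\zeta_*)\le\cF_T(\zeta_*,\mu_*)+O_\eps(1)$.

Next apply \eqref{eq:convex} at $(\zeta_*,\mu_*)$. Since $N\scp{\zeta_*}\xi=-N\int\rho_*G_\xi$, the linear term is $O_\eps(\sqrt N)\norm\xi$ by (i) and (iii). Thus
\[
 \mathcal G(\zeta_*+\xi)\ge\mathcal G(\zeta_*)+\tfrac N4\norm\xi^2-O_\eps(1).
\]
The map $\zeta\mapsto V_\zeta|_{B_5}$ is compact, so $\mathcal G$ has a minimiser $\zeta_N$ among the radial elements of $\cK\cap(L^2(B_3)\oplus0)$. By the last inequality $\norm{\zeta_N-\zeta_*}=O_\eps(T)$. In particular $\zeta_N$ is an interior point. Put $m_N=m(\zeta_N)$. The vector $\Tr[\gamma_T(\mathsf h)\Psi]$ is radial and lies in $L^2(B_3)\oplus0$. The Euler--Lagrange equation therefore says that it equals $N\zeta_N$, and this is \eqref{eq:sc}.
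\end{proof}

Put $\cE_N=\cF_0(\zeta_N,m_N)$. By Weyl's law, $\cE_N=N\cE(\rho_*)+o(N)$. Let $t=sT$ with $s>0$ fixed. The function $\gamma_t-\gamma_0$ is odd away from the origin, and $\int(f_t-f_0)=\pi^2t^2/6$. So Proposition~\ref{prop:weyl}(ii) gives
\begin{equation}\label{eq:somm}
 \cF_t(\zeta_N,m_N)=\cE_N-as^2+o(1),\qquad\Tr[(\gamma_t-\gamma_0)(\mathsf h)G]=o(\sqrt N)\norm G_{C^{p_0+1}} .
\end{equation}
In particular $\Tr\gamma_0(\mathsf h)=N+o(\sqrt N)$. The following lemma is Bethe's count for independent particles.

\begin{lemma}\label{lem:free}
Let $E>0$. There are at least $\exp((2\sqrt{aE}-o(1))\sqrt N)$ sets of $N$ eigenstates of $h_{\zeta_N}$, all with eigenvalues below $5$, whose eigenvalues have sum at most $\cE_N-\frac N2\norm{\zeta_N}^2+E$.
\end{lemma}

\begin{proof}
Fix $s>0$ with $as^2<E$, and a large number $A$. Start from the configuration in which the states with $e_i\le0$ are occupied, where $e_i$ are the eigenvalues of $\mathsf h$. Reverse the occupation of each state with $|e_i|\le AT$, independently, with probability $\gamma_{sT}(|e_i|)$.

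By Proposition~\ref{prop:weyl}(ii) and Chebyshev's inequality, the following hold with probability tending to one. The particle number is $N+o(\sqrt N)$. The sum of $|e_i|$ over the reversed states is at most $as^2+o(1)$. The probability of the configuration obtained is $\exp(-(2as-\delta_A+o(1))\sqrt N)$, where $\delta_A\to0$ as $A\to\infty$.

Hence there are at least $\exp((2as-\delta_A-o(1))\sqrt N)$ configurations with the first two properties. We correct their particle number to $N$ by reversing $o(\sqrt N)$ states with $AT<|e_i|\le2AT$. This is injective and costs energy $o(1)$. Finally let $A\to\infty$ and $as^2\uparrow E$.
\end{proof}

\subsection{Mean-field case without spherical symmetry}

\begin{thm}\label{thm:mf}
For every fixed $s\ge0$, uniformly in $\zeta\in\cK$,
\[
 \cF_{sT}(\zeta,m_N)\ge\cE_N-as^2+\tfrac N4\norm{\zeta-\zeta_N}^2-o(1).
\]
\end{thm}

\begin{proof}
For $s>0$ use \eqref{eq:convex} at $(\zeta_N,m_N)$ with $\xi=\zeta-\zeta_N$. By \eqref{eq:sc} the linear term is $\Tr[(\gamma_{sT}-\gamma_T)(\mathsf h)G_\xi]$. By \eqref{eq:somm} this is $o(\sqrt N)\norm\xi$, which is bounded by $\frac N{12}\norm\xi^2+o(1)$. The case $s=0$ follows, because $\cF_0\ge\cF_{sT}$ for every $s>0$.
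\end{proof}

We turn this into a count for the operators
\[
 K_\zeta=\sum_{i=1}^N\big(-\hbar^2\Delta_{x_i}+V_\zeta(x_i)\big)+\tfrac N2\norm\zeta^2\qquad\text{on }\textstyle\bigwedge^NL^2(\R^3;\mathbb C^q).
\]

\begin{corollary}\label{cor:mf}
Uniformly in $\zeta\in\cK$ we have $K_\zeta\ge\cE_N-o(1)$, and for $0<E<S$
\[
 \Tr\one_{(-\infty,\cE_N+E]}(K_\zeta)\le\exp\big((2\sqrt{aE}+o(1))\sqrt N\big).
\]
\end{corollary}

\begin{proof}
Let $\tilde h=-\hbar^2\Delta+V_\zeta-m_N$ on $\R^3$. By the Agmon estimates, $K_\zeta$ equals $\cF_0(\zeta,m_N)+o(1)$ plus a non-negative excitation energy. The latter is the sum of $|\tilde h|$ over the holes below zero and the particles above zero. Theorem~\ref{thm:mf} with $s=0$ gives the first claim. It also shows that the trace vanishes unless $\norm{\zeta-\zeta_N}=O_\eps(T)$.

For such $\zeta$ we have $V_\zeta(\infty)-m_N=S+o(1)$. Fix $E<E'<S$. The states that we count have no particle with $\tilde h>E'$. Below $E'$ the operator $\tilde h$ has $O_\eps(N)$ eigenvalues $\tilde e_i$, by the Cwikel--Lieb--Rozenblum bound. With $t=sT$, the number of states is therefore at most
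\[
 e^{(\cE_N+E-\cF_0(\zeta,m_N)+o(1))/t}\prod_{\tilde e_i\le E'}\big(1+e^{-|\tilde e_i|/t}\big)
 \le e^{(\cE_N+E-\cF_t(\zeta,m_N)+o(1))/t}.
\]
Here the eigenvalues $\tilde e_i>1$ contribute a factor $1+o(1)$, and the others were replaced by those of $h_\zeta-m_N$. By Theorem~\ref{thm:mf} the right side is at most $\exp(\sqrt N(E+as^2+o(1))/s)$. Take $s=\sqrt{E/a}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first work along a regular sequence. For $X=(x_1,\dots,x_N)$ let $\varrho_X=N^{-1}\sum_i\delta_{x_i}$, and abbreviate $Y(X)=Y(\varrho_X)$, $Z(X)=Z(\varrho_X)$ and $c(X)=c(\varrho_X)$. The interaction in $H$ is $\frac N2Y(X)$. We regard the vectors on which $H^{\rm int}$ acts as translation invariant functions of $X$.

\smallskip\noindent\emph{Step 1: localisation.}
Choose smooth functions $\alpha_0,\alpha_1$ of $Y(X)$ with $\alpha_0^2+\alpha_1^2=1$, such that $\alpha_0=1$ for $Y\le C_0/2$ and $\alpha_0=0$ for $Y\ge3C_0/4$. Since $|\nabla_{x_i}Y|\lesssim_\eps1/N$, the IMS localisation error is $o(1)$. On the support of $\alpha_1$ the interaction is at least $NC_0/4\ge\cE_N+N/2$.

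By Lemma~\ref{lem:centre} and the implicit function theorem, $c(X)$ is smooth and symmetric on $\{Y<C_0\}$, with $|\nabla_{x_i}c|\lesssim1/N$. It also commutes with translations. Put $\delta=N^{-2/3}$ and $g(X)=\delta^{-3/2}g_0(c(X)/\delta)$, where $g_0\in C_0^\infty(B_1)$ is real and normalised in $L^2$. The integral of $g^2$ over the translates of $X$ equals $1$.

Multiplication by $g$ therefore maps translation invariant functions supported in $\{Y\le3C_0/4\}$ isometrically into $\bigwedge^NL^2$. In the kinetic energy the cross term contains $\nabla g^2$, which integrates to zero over the translates. So the energy increases by at most
\[
 O(\hbar^2N^{-1}\delta^{-2})=O(N^{-1/3}).
\]

On the support of $g\alpha_0$, the vector $Z(X)$ is within $O_\eps(\delta)$ of the set
\[
 \mathcal Z=\{Z(X):Y(X)<C_0,\ c(X)=0\}\subset\cK .
\]
The first components of the elements of $\mathcal Z$ are bounded in every $C^p(B_3)$. Truncating Fourier series, we see that $\mathcal Z$ has a $\delta$-net $\zeta_1,\dots,\zeta_J\in\mathcal Z$ with $1+\log J\lesssim_\eps N^{1/10}$. Define
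\[
 d_j(X)=\norm{Z(X)-\zeta_j},\qquad\chi_j^2=\frac{e^{-d_j^2/\delta^2}}{\sum_ke^{-d_k^2/\delta^2}},\qquad\chi_j>0 .
\]
The entropy of the distribution $(\chi_j^2)_j$ is at most $\log J$. On the support of $g\alpha_0$ this gives
\[
 \sum_j\chi_j^2d_j^2\le\min_jd_j^2+\delta^2\log J\lesssim_\eps\delta^2N^{1/10}.
\]
Since $\norm{\nabla_{x_i}Z}\lesssim_\eps1/N$, differentiation gives
\[
 \hbar^2\sum_{i,j}|\nabla_{x_i}\chi_j|^2\lesssim_\eps\frac{\hbar^2}{N\delta^4}\sum_j\chi_j^2d_j^2\lesssim_\eps N^{-1/3+1/10}.
\]
By \eqref{eq:low} we have $H\ge K_{\zeta_j}-\frac N2d_j^2$, and $N\sum_j\chi_j^2d_j^2$ obeys the same bound $O_\eps(N^{-1/3+1/10})$.

We apply the IMS formula once more and collect these estimates. For every normalised $\Theta$ in the form domain of $H^{\rm int}$,
\begin{equation}\label{eq:IMS}
 \scp\Theta{H^{\rm int}\Theta}\ge(\cE_N+\tfrac N2)\norm{\alpha_1\Theta}^2+\sum_{j=1}^J\scp{\Theta_j}{K_{\zeta_j}\Theta_j}-o(1),\qquad\Theta_j=\chi_jg\alpha_0\Theta .
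\end{equation}
The error is uniform in $\Theta$, and the map $\Theta\mapsto(\alpha_1\Theta,\Theta_1,\dots,\Theta_J)$ is an isometry.

\smallskip\noindent\emph{Step 2: upper bound.}
By \eqref{eq:IMS} and Corollary~\ref{cor:mf} we have $E_N\ge\cE_N-o(1)$. For $0<E<E'<S$ the min--max principle gives, for large $N$,
\begin{equation}\label{eq:upper}
 \Tr\one_{(-\infty,\cE_N+E]}(H^{\rm int})\le\sum_{j=1}^J\Tr\one_{(-\infty,\cE_N+E']}(K_{\zeta_j})\le\exp\big((2\sqrt{aE'}+o(1))\sqrt N\big).
\end{equation}

\smallskip\noindent\emph{Step 3: lower bound.}
By \eqref{eq:up} we have $H\le K_{\zeta_N}$. Let $0<E'<E$. Apply Lemma~\ref{lem:free} with $E'$, and form the corresponding Slater determinants from the eigenfunctions of $-\hbar^2\Delta+V_{\zeta_N}$ on $\R^3$. On their span, $H\le\cE_N+E'+o(1)$.

Let $\bar x$ be the centre of mass. By the Agmon estimates, $|\bar x|^2\le N^{-1}\sum_i|x_i|^2\lesssim1$ as quadratic forms on this span. Hence
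\[
 H+N^{-1}|\bar x|^2=H^{\rm int}+N^{-1}(-\hbar^2\Delta_{\bar x}+|\bar x|^2)
\]
is at most $\cE_N+E$ there, for large $N$. The oscillator on the right is positive and has $O_\eps(N^4)$ eigenvalues below $E+1$. Since $H^{\rm int}\ge\cE_N-1$, it follows that
\begin{equation}\label{eq:lower}
 \Tr\one_{(-\infty,\cE_N+E]}(H^{\rm int})\ge\exp\big((2\sqrt{aE'}-o(1))\sqrt N\big).
\end{equation}
As $E>0$ is arbitrary, this shows in particular that $E_N=\cE_N+o(1)$. Letting $E'\to E$ in \eqref{eq:upper} and \eqref{eq:lower}, we obtain \eqref{eq:main} along every regular sequence.

\smallskip\noindent\emph{Step 4: the set $\mathcal S$.}
Fix $0<E<S$ and $\eta>0$. The set of $N$ with $|N^{-1/2}\log\cN_N(E)-2\sqrt{aE}|>\eta$ meets every regular sequence in a finite set. By Corollary~\ref{cor:regular} it has density zero. A diagonal argument gives one set $\mathcal S$ of density one that works for all rational $E$. By monotonicity it works for all $E\in(0,S)$.
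\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The finiteness of $\cN_N(E)$ for $E<S$ gives $\liminf(\Sigma_N-E_N)\ge S$. The statement about the $k_N$-th eigenvalue then follows by inverting \eqref{eq:main}.

For the opposite inequality, first let $N$ run through a regular sequence. We move one particle to infinity. By the HVZ theorem \cite[Section XIII.5]{RS}, $\Sigma_N$ is at most $(1-1/N)D(\infty)$ plus the lowest energy of the other $N-1$ particles. By \eqref{eq:square},
\[
 \frac1N\sum_{i<j\le N-1}D(x_i-x_j)\le\sum_{i\le N-1}\big(V_{\zeta_N}-N^{-1}D\big)(x_i)+\tfrac N2\norm{\zeta_N}^2 .
\]
We test with the Slater determinant of the lowest $N-1$ eigenfunctions of $-\hbar^2\Delta+V_{\zeta_N}$. By \eqref{eq:somm} and Proposition~\ref{prop:weyl}, the lowest $N$ eigenvalues have sum $\cE_N-\frac N2\norm{\zeta_N}^2+o(1)$, and the $N$-th one is $\mu_*+o(1)$. The expectation of $N^{-1}\sum_iD(x_i)$ tends to $\int D\rho_*$. With \eqref{eq:S} we get
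\[
 \Sigma_N\le\cE_N-\mu_*-\int D\rho_*+D(\infty)+o(1)=E_N+S+o(1).
\]
As in Step~4, this holds along a set of density one, which we intersect with $\mathcal S$.
\end{proof}

\appendix
\section{Bohr--Sommerfeld type estimates}\label{app}

The quantisation rule in Lemma~\ref{lem:BS} is classical. We include a proof because we need it uniformly up to both the circular and the radial orbits.

\begin{proof}[Proof of Lemma~\ref{lem:BS}]
Regard radial functions as smooth functions of $u=r^2$, extended to $[-1,25]$. For $0\le e\le6$ put
\[
 Q(u)=u(e-V(u))-L^2 .
\]
Then $Q''=-2+O(\eps^2)$. So $Q=z-y^2$, where $z=\max Q$ and $u=u(y)$ is a smooth change of variables that depends smoothly on $e$. Classical orbits correspond to $z\ge0$, and along them $\dot u=\pm4\sqrt Q$. Hence
\[
 \partial_eI=\frac1{4\pi}\int_0^\pi u'(\sqrt z\cos t)\,dt,\qquad
 \av g=\frac{\int_0^\pi((g\circ u)\,u')(\sqrt z\cos t)\,dt}{\int_0^\pi u'(\sqrt z\cos t)\,dt}.
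\]
The integrals are even in $\sqrt z$. These are therefore smooth functions of $(e,L^2)$ up to $z=0$.

Let $V_s=(1-s)u+sV$. Then $\partial_sI=-\partial_eI\,\av{V-u}_s$, where the average is taken for $V_s$. So $\sE(I,L)$ is the value at $s=1$ of the solution of
\begin{equation}\label{eq:ode}
 \frac{de}{ds}=\av{V-u}_s(e,L^2),\qquad e(0)=4I+2L .
\end{equation}
This gives the smoothness on $\Gamma$ and the expansion \eqref{eq:Eexp}.

Next let $\varphi$ be an eigenfunction with eigenvalue $e\le6$, and take $L=L_\ell$. Hardy's inequality shows that $z>0$. Let $v$ be the reduced radial function and $V_\ell=V+\hbar^2\ell(\ell+1)/r^2$. Then
\[
 \hbar^2(v^2)'''=4(V_\ell-e)(v^2)'+2V_\ell'v^2 .
\]
Multiply by $rf(r^2)$, cut off outside $B_4$, and integrate by parts. The boundary terms at $r=0$ vanish. Using Agmon's estimate and $\hbar^2\ell(\ell+1)=L^2-\hbar^2/4$, we get
\begin{equation}\label{eq:hyper}
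 \scp\varphi{(2Qf'+Q'f)\varphi}=O(\hbar^2\norm f_{C^3}).
\end{equation}

We claim that the equation $2Qf'+Q'f=g-\av g$ has a solution with $\norm f_{C^3}\lesssim\norm g_{C^{p_0}}$, uniformly in $z>0$. Normalise $\norm g_{C^{p_0}}=1$, with $p_0$ large. In the variable $y$ the equation reads
\[
 2(z-y^2)\partial_yf-2yf=k(y),\qquad\text{where }\int_0^\pi k(\sqrt z\cos t)\,dt=0 .
\]
The left side always has this zero mean property. Subtracting from $f$ a quadratic polynomial with bounded coefficients, we may assume that $k=k(0)+O(y^4)$. Then $k(0)=O(z^2)$. With $y=\sqrt z\,\xi$ the equation becomes
\[
 (1-\xi^2)\partial_\xi f-\xi f=\tilde k(\xi),\qquad|\partial_\xi^j\tilde k|\lesssim z^{3/2}(1+|\xi|)^{4-j}\quad(j\le4).
\]
Near $\xi=\pm1$, and for $\pm\xi\ge1$, its regular solution is
\[
 f(\xi)=|1-\xi^2|^{-1/2}\int_{\pm1}^\xi\operatorname{sgn}(1-t^2)\,|1-t^2|^{-1/2}\,\tilde k(t)\,dt .
\]
The two formulas agree on $(-1,1)$ by the zero mean property. They give $|\partial_\xi^jf|\lesssim z^{3/2}(1+|\xi|)^{3-j}$ for $j\le3$. Thus $|\partial_y^jf|\lesssim1$, which proves the claim.

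Together with \eqref{eq:hyper} this gives $\scp\varphi{g\varphi}=\av g(e,L_\ell^2)+O(\hbar^2\norm g_{C^{p_0}})$. By the Feynman--Hellmann formula, the eigenvalue $e_{n\ell}(s)$ for the potential $V_s$ solves \eqref{eq:ode} up to an error $O(\hbar^2)$. At $s=0$ it equals $\hbar(4n+2\ell+3)=4I_n+2L_\ell$, up to an exponentially small term. Gr\"onwall's lemma gives $e_{n\ell}=\sE(I_n,L_\ell)+O(\hbar^2)$, and the formula for the matrix elements follows.
\end{proof}

\end{document}
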